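# The Northcott property for Faltings heights of CM abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in each dimension only finitely many CM abelian varieties have bounded Faltings height. Mocz proved this assuming the Colmez and Artin conjectures. More precisely, we show that the height is comparable to the logarithm of the discriminant of the centre of the endomorphism ring. The proof combines type norms, an interpolation bound for superspecial points, and the recent zero-free half-plane for Dedekind zeta functions.

## 1. Introduction

An abelian variety $A/\overline{\mathbb Q}$ of dimension $g$ has *CM* if $\operatorname{End}^0(A)=\operatorname{End}(A)\otimes\mathbb Q$ contains a commutative semisimple algebra of dimension $2g$. We do not assume that $A$ is simple or polarized, or that its endomorphism ring is maximal. Write $h_F(A)$ for the stable Faltings height, and $\Delta(A)\ge3$ for the absolute discriminant of the centre of $\operatorname{End}(A)$.

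Faltings' finiteness theorem requires bounds on both the height and the degree of a field of definition. The *CM Northcott problem* asks whether the height bound alone suffices for CM abelian varieties.

### Previous results

The known approach goes through Colmez's conjectural formula for $h_F(A)$ in terms of Artin $L$-functions [C1].

- Colmez [C2] proved a lower bound of order $\log\Delta$ for elliptic curves with CM by a maximal order.
- Mocz [Mo] proved finiteness within one isogeny class. She proved it in general **assuming the Colmez and Artin conjectures**.
- Colmez's formula is known for special classes of fields, such as abelian fields [C1, Ob] and Weyl CM fields [BM].
- The formula is also known on average over CM types [AGHM, YZ]. The average bounds each individual height from above, as in [T2], but does not force each one to be large.

To my knowledge, the general problem was open even under the generalized Riemann hypothesis.

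### New results

**Theorem 1.** *For each $g\ge1$ there is $C=C(g)>0$ such that every CM abelian variety $A/\overline{\mathbb Q}$ of dimension $g$ satisfies*
$$C^{-1}\log\Delta(A)-C\ \le\ h_F(A)\ \le\ C\log\Delta(A).$$
*Moreover, $A$ has a model over a number field of degree at most $\exp\big(C(h_F(A)+C)\big)$.*

The lower bound and the degree bound are new. The upper bound follows from a known argument, and shows that the lower bound has the right order for every $A$.

**Corollary 2.** *For all $g$ and $B$, there are only finitely many isomorphism classes of CM abelian varieties $A/\overline{\mathbb Q}$ of dimension $g$ with $h_F(A)\le B$.*

**Corollary 3.** *Let $S$ be a Shimura variety of abelian type, with a projective immersion over $\overline{\mathbb Q}$ and the associated Weil height $h$. There are $c,C>0$ such that every special point $x\in S$ satisfies*
$$h(x)\ge c\log[\mathbb Q(x):\mathbb Q]-C.$$
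*In particular, only finitely many special points have bounded height.*

We use one result from recent preprints.

**Theorem Z** (Cureton–Thorner [CT, Theorem 1.1]). *For every number field $M$, the function $\zeta_M(s)$ has no zero with $\operatorname{Re}s>31/32$.*

Liu [L] obtains a wider half-plane, and both works build on [OAI]. Any fixed half-plane would suffice here. Theorem Z is used only in §5.

### Method

Kılıçer and Streng [KS] solve the CM class number one problem in genus 2 by controlling the field of moduli through the reflex type norm, and comparing the outcome with an analytic estimate. Two kinds of primes play opposite roles in their work. A prime fixed by complex conjugation has a rigid type norm [KS, Lemma 4.4 and Table 1]. A small totally split prime cannot have its type norm generated by a Weil number [KS, Lemma 5.3, after Louboutin].

A similar dichotomy appears here, for fields of moduli of unbounded degree. Split primes show that a CM point has many conjugates. Primes whose Frobenius is complex conjugation force all these conjugates into the superspecial locus modulo $p$. We show that functions on this locus can be interpolated in degree $O(p)$. A determinant argument then shows that each such prime contributes $\gg(\log p)/p$ to the height.

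From §3 on, constants are positive and depend only on $g$, unless stated otherwise.

## 2. A height inequality in projective space

Let $h$ be the absolute logarithmic Weil height on $\mathbb P^m(\overline{\mathbb Q})$, defined using maximum norms.

A finite set $\Sigma\subset\mathbb P^m(\overline{\mathbb F}_p)$ has *interpolation degree at most $e$* if, for each $\xi\in\Sigma$, some form of degree $e$ vanishes on $\Sigma\setminus\{\xi\}$ but not at $\xi$. In an affine chart containing $\Sigma$, every function on $\Sigma$ is then given by a polynomial of degree at most $e$. The property passes to subsets.

**Proposition 4.** *Let $x\in\mathbb P^m(\overline{\mathbb Q})$ have degree $n$, and let $S$ be its set of conjugates. Let $\mathcal P$ be a set of primes $p\le n^{1/m}$ that are unramified in $\mathbb Q(x)$. Suppose that for each $p\in\mathcal P$ there is an integer $D_p\ge1$ such that the reduction of $S$ at every place above $p$ has interpolation degree at most $D_p-1$. Then*
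$$h(x)\ \ge\ \frac12\sum_{p\in\mathcal P}\frac{\log p}{D_p}-\log(m+1)-3 .$$

For $m=1$ this is the discriminant argument of Bombieri and Zannier [BZ]. The proof is also related to the $p$-adic determinant method of Heath-Brown and Salberger.

*Proof.* The case $n=1$ is trivial, so let $n\ge2$.

**Step 1: the Hilbert function.** Let $M_k$ be the matrix of values of the monomials of degree $k$ (rows) at the points of $S$ (columns). Let $H(k)$ be its rank.

After permuting coordinates, write $x=(1:t_1:\dots:t_m)$. Put $F=\mathbb Q(x)$, and let $F_k\subset F$ be the $\mathbb Q$-span of the monomials of degree at most $k$ in the $t_i$. Then $H(k)=\dim F_k$. Let $T\ge1$ be least with $F_T=F$. Counting monomials gives
$$n\le (T+1)^m,\qquad n\le(m+1)^T. \tag{1}$$

Choose a nonzero linear form $\lambda:F\to\mathbb Q$ that vanishes on $F_{T-1}$. Since $F$ is a field, the pairing $(a,b)\mapsto\lambda(ab)$ is nondegenerate. The spaces $F_i$ and $F_{T-1-i}$ are orthogonal for it, so
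$$H(i)+H(T-1-i)\le n\qquad(0\le i<T).$$
(This is the classical inequality for Cayley–Bacharach sets.) Summing over $i$ gives
$$\sum_{i\ge0}\big(n-H(i)\big)\ge \frac{nT}2. \tag{2}$$

**Step 2: divisibility.** Fix $p\in\mathcal P$ and put $D=D_p$. Let $L$ be the normal closure of $F$, and fix a place of $L$ above $p$. It is unramified, so it comes from an embedding of $L$ in the fraction field of $W=W(\overline{\mathbb F}_p)$. Represent the points of $S$ by primitive vectors over $W$. We claim that every $n\times n$ minor of $M_T$ then has valuation at least
$$n\Big(\frac{T}{2D}-1\Big). \tag{3}$$

The ideal generated by these minors is unchanged by a coordinate change in $\mathrm{GL}_{m+1}(W)$, and by scaling the points by units. Some hyperplane over $\overline{\mathbb F}_p$ avoids the reduction of $S$. We may therefore assume that $S$ lies in the affine chart $W^m$.

Let $B_k\subset W^n$ be the module of value vectors on $S$ of polynomials over $W$ of degree at most $k$. It has rank $H(k)$, and $B_T$ is the row module of $M_T$.

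By the interpolation hypothesis, for each monomial $\mu$ of degree $D$ there is a polynomial
$$P_\mu=\mu-(\text{terms of degree}<D)$$
over $W$ whose values on $S$ lie in $pW$. A monomial of degree at least $jD$ can be written as $\mu_1\cdots\mu_j\nu$ with each $\mu_i$ of degree $D$. Subtracting $P_{\mu_1}\cdots P_{\mu_j}\nu$ lowers its degree and does not change its values on $S$ modulo $p^j$. Repeating this gives
$$B_T\subset B_{jD-1}+p^jW^n\qquad(j\ge1).$$

Hence $W^n/B_T$ surjects onto $(W/p^j)^{\,n-H(jD-1)}$. So at least $n-H(jD-1)$ of the elementary divisors of $B_T$ are divisible by $p^j$. Since $n-H(i)$ is nonincreasing, every maximal minor has valuation at least
$$\sum_{j\ge1}\big(n-H(jD-1)\big)\ \ge\ \frac1D\sum_{i\ge D}\big(n-H(i)\big)\ \ge\ \frac1D\Big(\frac{nT}2-nD\Big),$$
by (2). This proves (3).

**Step 3: the product formula.** Choose coordinates in $L$ for the points of $S$, and a nonzero $n\times n$ minor $\delta$ of $M_T$. At each place $v$ of $L$,
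$$|\delta|_v\le\epsilon_v\prod_{s\in S}\|s\|_v^T .$$
Here $\epsilon_v=n!$ if $v$ is archimedean, $\epsilon_v=p^{-n(T/(2D_p)-1)}$ if $v$ lies above $p\in\mathcal P$, and $\epsilon_v=1$ otherwise. Apply the product formula and divide by $nT$:
$$h(x)\ge\sum_{p\in\mathcal P}\frac{\log p}{2D_p}-\frac1T\sum_{p\in\mathcal P}\log p-\frac{\log n}T .$$
By (1), we have $\log n\le T\log(m+1)$, and every $p\in\mathcal P$ is at most $T+1$. Chebyshev's bound gives $\sum_{p\in\mathcal P}\log p\le(T+1)\log4<3T$. ∎

## 3. Interpolation on the superspecial locus

Let $X$ be the fine moduli scheme over $\mathbb Z[1/3,\zeta_3]$ of principally polarized abelian varieties of dimension $g$ with symplectic level $3$ structure. We regard it as a scheme over $\mathbb Z[1/3]$.

By [FC, IV.6.7 and V.5.8], $X$ is open in a smooth projective $\mathbb Z[1/3]$-scheme $Y$ over which the universal abelian scheme extends to a semi-abelian scheme. Let $\Omega$ be its bundle of invariant differentials, of rank $g$. Fix an embedding $Y\subset\mathbb P^m_{\mathbb Z[1/3]}$ such that $\Omega(1)$ and $\Omega^\vee(1)$ are globally generated. This defines a Weil height $h$ on $X(\overline{\mathbb Q})$.

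If $A_x$ is the abelian variety attached to $x\in X(\overline{\mathbb Q})$, then
$$h(x)\le C_1h_F(A_x)+C_2. \tag{4}$$
Indeed, let $h^*$ be the height from an embedding of the minimal compactification by $(\det\Omega)^k$. Faltings' comparison [F, §3; FC, V.4] gives
$$|h^*(x)-k\,h_F(A_x)|\ll\log(2+h^*(x)).$$
Also $h\ll h^*+1$ on $X(\overline{\mathbb Q})$, because the morphism $X_{\mathbb Q}\to\mathbb P^m$ is given by polynomials on each member of a finite open cover. Together these give (4).

In characteristic $p\neq3$, Verschiebung induces a map of vector bundles
$$V:\Omega\to\Omega^{(p)}$$
on $Y_{\mathbb F_p}$, where $\Omega^{(p)}$ is the Frobenius pullback. Let $\Sigma_p\subset X(\overline{\mathbb F}_p)$ be the set where $V$ vanishes. These are the *superspecial* points.

**Proposition 5.** *There is $p_0=p_0(g)>3$ such that, for $p\ge p_0$, the set $\Sigma_p$ is finite and has interpolation degree at most $mp$.*

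*Proof.* Let $Z\subset Y_{\mathbb F_p}$ be the zero scheme of $V$.

**Step 1: $Z$ is cut out in $\mathbb P^m$ by forms of degree $p+1$.** Let $\mathcal I$ be the ideal sheaf of $Y$. By Serre's theorems over $\mathbb Z[1/3]$, we can choose $p_0>3$ such that, for all $k\ge p_0$, the sheaf $\mathcal I(k)$ is globally generated and
$$H^1(\mathbb P^m,\mathcal I(k))=H^1(Y,\mathcal O(k))=0.$$
For these $k$, the scheme $Y_{\mathbb F_p}$ is cut out by forms of degree $k$. Since $Y$ is flat, every section of $\mathcal O(k)$ on $Y_{\mathbb F_p}$ lifts to $Y$, and so comes from a form of degree $k$.

Let the global sections $a_i$ generate $\Omega(1)$, and let the $b_j$ generate $\Omega^\vee(1)$. The Frobenius pullbacks $b_j^{(p)}$ generate $(\Omega^{(p)})^\vee\otimes\mathcal O(p)$. So $Z$ is cut out in $Y_{\mathbb F_p}$ by the sections
$$\langle Va_i,\ b_j^{(p)}\rangle\in H^0\big(Y_{\mathbb F_p},\mathcal O(p+1)\big).$$
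Taking $k=p+1$ proves the claim.

**Step 2: the tangent space of $Z$ at each $\xi\in\Sigma_p$ is zero.** This is well known; we recall the proof. Let $\mathcal H\supset\Omega$ be the first de Rham cohomology bundle on $X_{\mathbb F_p}$, with its Gauss–Manin connection $\nabla$. Verschiebung extends to a surjection $\mathcal H\to\Omega^{(p)}$. Its kernel $\mathcal N$, the conjugate filtration, is a subbundle of rank $g$ that is stable under $\nabla$.

Thus $Z\cap X$ is the zero scheme of the map $\Omega\to\mathcal H/\mathcal N$, and $\Omega_\xi=\mathcal N_\xi$. Since $\mathcal N$ is stable under $\nabla$, the derivative of this map at $\xi$ in a direction $\partial$ is
$$a\longmapsto \nabla_\partial a\bmod\Omega_\xi .$$
This is the Kodaira–Spencer class of $\partial$. The Kodaira–Spencer map of $X$ is injective [FC, III.9], so $T_\xi Z=0$. In particular, $\Sigma_p$ is finite.

**Step 3: interpolation.** Choose an affine chart over $\overline{\mathbb F}_p$ that contains $\Sigma_p$, with coordinates $t_1,\dots,t_m$. Fix $\xi\in\Sigma_p$. By Steps 1 and 2, there are polynomials $f_1,\dots,f_m$ of degree at most $p+1$ that vanish on $\Sigma_p$ and have independent differentials at $\xi$. Write
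$$f_i=\sum_jf_{ij}\cdot(t_j-\xi_j),\qquad\deg f_{ij}\le p .$$
The classical Bézoutian $\det(f_{ij})$ has degree at most $mp$. At $\xi$ it equals the Jacobian determinant, which is nonzero. At any other $\eta\in\Sigma_p$ it vanishes, because the matrix $(f_{ij}(\eta))$ kills the vector $\eta-\xi$. ∎

Proposition 4 with $D_p=mp+1$ now gives the following result, which does not assume CM.

**Theorem 6.** *Let $x\in X(\overline{\mathbb Q})$ have degree $n$. Let $\mathcal P$ be a set of primes with $p_0\le p\le n^{1/m}$. Suppose that each $p\in\mathcal P$ is unramified in $\mathbb Q(x)$, and that $A_x$ has good superspecial reduction at every place above $p$. Then*
$$h(x)\ge\frac1{2(m+1)}\sum_{p\in\mathcal P}\frac{\log p}p-\log(m+1)-3 .$$

## 4. Type norms

Let $x\in X(\overline{\mathbb Q})$ have degree $n$, and suppose that $A=A_x$ has CM. Let $R$ be the centre of $\operatorname{End}(A)$, and put $E=R\otimes\mathbb Q$ and $\Delta=\Delta(A)$.

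The variety $A$ is isogenous to a product $\prod A_i^{n_i}$, where the $A_i$ are simple and pairwise non-isogenous, with primitive CM types $(K_i,\Phi_i)$. Thus $E=\prod K_i$.

Let $N\subset\overline{\mathbb Q}$ be the compositum of the normal closures of the $K_i$. It is a Galois CM field. Put $G=\operatorname{Gal}(N/\mathbb Q)$, and let $\iota\in G$ be complex conjugation, which is central. We have $|G|\le(2g)!$ and $\log|d_N|\ll\log\Delta$. Every prime that ramifies in $N$ divides $\Delta$.

The characters of $E$ on the invariant differentials of $A$ form the set $\Phi=\bigsqcup\Phi_i$, and
$$\operatorname{Hom}(E,N)=\Phi\sqcup\iota\Phi.$$
The types $(K_i,\Phi_i)$ are primitive and pairwise non-isomorphic. This means that
$$\text{the sets }\ G_\tau=\{\sigma\in G:\sigma\tau\in\Phi\},\quad\tau\in\operatorname{Hom}(E,N),\ \text{ are pairwise distinct.} \tag{5}$$

The *reflex type norm* is the homomorphism of tori $r:N^\times\to E^\times$ defined by
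$$\tau(r(s))=\prod_{\sigma\in G_\tau}\sigma^{-1}(s). \tag{6}$$
It satisfies $r(s)\overline{r(s)}=\mathrm N_{N/\mathbb Q}(s)$.

Let $\widehat\Lambda=H_1(A(\mathbb C),\widehat{\mathbb Z})$, and let $U\subset\mathrm{GSp}(\widehat\Lambda)$ be the kernel of reduction modulo $3$. Write $\dagger$ for the Rosati involution. We use the main theorem of complex multiplication in the following form [Mi, §§11–14].

> The extension $N(x)/N$ is abelian. The Artin symbol of a finite idèle $s$ of $N$ fixes $x$ if and only if $r(s)\in uU$ for some $u\in\operatorname{End}^0(A)^\times$ with $u^\dagger u\in\mathbb Q^\times$.

**Lemma 7.** *Every prime $p\nmid3\Delta$ is unramified in $N(x)$. If its Frobenius in $G$ is $\iota$, then $A$ has good superspecial reduction at every place above $p$.*

By (6), a prime of $N$ with Frobenius $\iota$ has type norm $(p)$. The second assertion is the familiar geometric counterpart of this fact, due to Deuring when $g=1$.

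*Proof.* The order $R$ is maximal at $p$. So $r$ maps the local units above $p$ into $(R\otimes\mathbb Z_p)^\times$, and their images lie in $U$. Hence $N(x)/N$ is unramified above $p$. So is $N/\mathbb Q$.

Fix a place above $p$. CM abelian varieties have potentially good reduction, so $A$ and its endomorphisms extend over the valuation ring $\mathcal O$ of a sufficiently large local field containing $N$.

Since $p\nmid\Delta$, we have $R\otimes\mathcal O\cong\prod_\tau\mathcal O$. Thus the characters $\tau$ remain distinct after reduction. At the reduced point $\xi$, the ring $R$ acts on $\Omega_\xi$ through the reductions of the characters in $\Phi$. It acts on $\Omega_\xi^{(p)}$ through their $p$-th powers, which are the reductions of the characters in $\iota\Phi$. The map $V$ commutes with $R$, and $\Phi\cap\iota\Phi=\varnothing$. So $V=0$ at $\xi$. ∎

The next lemma extends [KS, Lemma 5.3] to all dimensions and orders. The use of pairs of primes follows Ellenberg and Venkatesh [EV]. The resulting polynomial bound for Galois orbits is known [T1, T2], but this direct proof does not need the averaged Colmez formula.

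**Lemma 8.** *There is $b=b(g)$ with the following property. Let $p<q$ be primes that do not divide $3\Delta$ and that split completely in $N$. If primes $\mathfrak p\mid p$ and $\mathfrak q\mid q$ of $N$ have the same Frobenius in $\operatorname{Gal}(N(x)/N)$, then $\Delta\le q^b$.*

*Proof.* Let $s$ be the idèle with component $p$ at $\mathfrak p$, component $q^{-1}$ at $\mathfrak q$, and $1$ elsewhere. Its Artin symbol fixes $x$, so $r(s)\in uU$ with $u$ as above.

We have $u\widehat\Lambda=r(s)\widehat\Lambda$, and $r(s)$ commutes with $\operatorname{End}^0(A)$. So conjugation by $u$ preserves the lattice $\operatorname{End}(A)$. It also preserves the positive definite form $\operatorname{Tr}(ff^\dagger)$, because $u^\dagger u$ is rational. The lattice has rank at most $4g^2$, so this automorphism has finite order dividing some $k=k(g)$. Therefore $u^k\in E$.

The element $u^{-k}r(s)^k$ lies in both $U$ and $E\otimes\mathbb A_f$, so it is a unit of $\widehat R=R\otimes\widehat{\mathbb Z}$. By (6) and the maximality of $R$ at $p$ and $q$, we also have $q\,r(s)\in\widehat R$. Hence
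$$\beta=q^ku^k\in R .$$
The number $\beta\bar\beta$ is a positive rational, and its valuations show that $\beta\bar\beta=(pq)^k$. So $|\tau\beta|\le q^k$ for every $\tau$.

The primes $\sigma^{-1}\mathfrak p$, for $\sigma\in G$, are distinct. By (6), the valuation of $\tau\beta$ at $\sigma^{-1}\mathfrak p$ is $k$ if $\sigma\in G_\tau$, and $0$ otherwise. By (5), the numbers $\tau\beta$ are therefore pairwise distinct. So $\mathbb Z[\beta]$ has finite index in $R$, and
$$\Delta\le\prod_{\tau\ne\tau'}|\tau\beta-\tau'\beta|\le(2q^k)^{4g^2}.$$
Take $b=4g^2(k+1)$. ∎

## 5. Proofs of the main results

### Counting primes

Keep the notation of §4. Let $M$ be $N$ or its maximal real subfield $N^+$. Both are Galois over $\mathbb Q$.

By Theorem Z and the functional equation, the nontrivial zeros of $\zeta_M$ have real part in $[1/32,31/32]$. The truncated explicit formula [LO, Theorem 7.1] then gives, for $y\ge2$,
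$$\sum_{\substack{p\le y\\ p\text{ splits completely in }M}}\log p=\frac y{[M:\mathbb Q]}+O\big(y^{31/32}\log y\,\log(\Delta y)\big).$$

A prime unramified in $N$ splits completely in $N^+$ exactly when its Frobenius is $1$ or $\iota$. Put $y_0=(\log\Delta)^{100}$. Subtracting the two estimates and removing the primes that divide $3\Delta$, we obtain
$$\sum_{\substack{p\le y,\ p\nmid3\Delta\\ \operatorname{Frob}_p=\sigma}}\log p=\frac y{|G|}+O(y^{0.99})\qquad(y\ge y_0,\ \sigma\in\{1,\iota\}). \tag{7}$$

### The principally polarized case

Apply (7) with $\sigma=1$ and $y=\frac12\Delta^{1/b}$. For large $\Delta$, it gives at least $\Delta^{1/(2b)}$ split primes up to $y$ that do not divide $3\Delta$. Choose one prime of $N$ above each. By Lemma 8, their Frobenius elements in $\operatorname{Gal}(N(x)/N)$ are distinct. This group has order at most $n$. So, for all $\Delta$,
$$\log\Delta\le2b\log n+O(1). \tag{8}$$

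Now let $\mathcal P$ be the set of primes $p\nmid3\Delta$ with Frobenius $\iota$ and $p_0\le p\le n^{1/m}$. Partial summation in (7) gives
$$\sum_{p\in\mathcal P}\frac{\log p}p\ \ge\ \frac1{|G|}\Big(\frac{\log n}m-100\log\log\Delta\Big)-O(1).$$
(This is trivial if $n^{1/m}<y_0$.) By (8), we have $100\log\log\Delta\le(\log n)/(2m)+O(1)$. By Lemma 7, Theorem 6 applies to $\mathcal P$. Hence
$$h(x)\ge\frac{\log n}{4m(m+1)(2g)!}-O(1). \tag{9}$$

Combining (4), (8) and (9), we obtain
$$\max\{h(x),\ \log n,\ \log\Delta\}\le C_3h_F(A_x)+C_4 \tag{10}$$
for every CM point $x\in X(\overline{\mathbb Q})$.

### The lower bound and degree bound in Theorem 1

Let $A$ be any CM abelian variety of dimension $g$. By Zarhin's trick, $A'=(A\times A^\vee)^4$ has a principal polarization. It has CM and dimension $8g$, and $h_F(A')=8h_F(A)$.

Restriction to one factor $A$ embeds the centre of $\operatorname{End}(A')$ in the centre of $\operatorname{End}(A)$. The index is finite, since $A'$ is isogenous to $A^8$. So $\Delta(A)\le\Delta(A')$.

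Choose a moduli point $x'$ for $A'$, and apply (10) in dimension $8g$. This gives the lower bound in Theorem 1.

The variety $A'$ has a model over $\mathbb Q(x')$ with rational $3$-torsion. All its endomorphisms are then defined over $\mathbb Q(x')$, by [Si]. So its direct factor $A$ has a model over the same field, and (10) gives the degree bound.

### The upper bound in Theorem 1

We follow the argument of [T2]. Let $R$, $E$ and $K_i$ be attached to $A$ as in §4, and put $f=[\mathcal O_E:R]$. Then $\Delta(A)=f^2\prod|d_{K_i}|$.

Replacing the period lattice $\Lambda$ by $\mathcal O_E\Lambda$ gives an isogeny of degree at most $f^{2g}$. This changes the height by at most $g\log f$. The new lattice is a direct sum of ideals of the rings $\mathcal O_{K_i}$. So the new variety is a product of varieties with CM by these maximal orders.

It therefore suffices to treat CM by the maximal order of a CM field $K$ of degree at most $2g$. In this case the height depends only on the CM type [C1]. Let $\chi$ be the quadratic character of $K/K^+$. By [AGHM, YZ] and the functional equation, the average height over the CM types of $K$ is
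$$\frac14\log\frac{|d_K|}{d_{K^+}}+\frac12\frac{L'}{L}(1,\chi)+O(1).$$

The function $L(s,\chi)$ has $O(\log|d_K|)$ zeros within distance $1$ of $s=1$. By Theorem Z, each is at distance at least $1/32$. The usual partial fraction expansion gives $(L'/L)(1,\chi)\ll\log|d_K|$.

The average is thus $O(\log|d_K|)$. It has at most $2^g$ terms, and each is bounded below by a constant. So each term is $O(\log|d_K|)$. This completes the proof of Theorem 1. ∎

### Proof of Corollary 2

Suppose that $h_F(A)\le B$. By (10), the point $x'$ attached to $A'=(A\times A^\vee)^4$ has bounded height and bounded degree. Northcott's theorem leaves finitely many possibilities for $x'$, and hence for $A'$. An abelian variety has only finitely many abelian subvarieties up to isomorphism [LOZ]. So there are finitely many possibilities for $A$. ∎

### Proof of Corollary 3

We may assume that $S$ is geometrically connected. By the definition of abelian type, for some $g$ there are quasi-finite morphisms
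$$S\longleftarrow S'\longrightarrow X_{\overline{\mathbb Q}}$$
such that the left one is surjective, and preimages of special points of $S$ map to CM points.

Under a quasi-finite morphism of quasi-projective varieties over $\overline{\mathbb Q}$, both $1+h$ and the degree of a point change by bounded factors. So the inequality follows from (9), with constants depending on $S$ and its immersion. Finiteness follows from Northcott's theorem. ∎

**Remark.** Within a fixed isogeny class, the field $N$ is fixed. The classical Chebotarev theorem then gives (7) with error $O_N(y/\log^2y)$, which suffices for the argument. So the bound $h_F(A)\ge c(g)\log\Delta(A)-C(g,N)$ holds without Theorem Z. This is a quantitative form of Mocz's unconditional theorem.

## References

- [AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).
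- [BM] A. Barquero-Sanchez, R. Masri, *On the Colmez conjecture for non-abelian CM fields*, arXiv:1604.01057.
- [BZ] E. Bombieri, U. Zannier, *A note on heights in certain infinite extensions of $\mathbb Q$*, Rend. Lincei Mat. Appl. 12 (2001).
- [C1] P. Colmez, *Périodes des variétés abéliennes à multiplication complexe*, Ann. of Math. 138 (1993).
- [C2] P. Colmez, *Sur la hauteur de Faltings des variétés abéliennes à multiplication complexe*, Compositio Math. 111 (1998).
- [CT] Cureton and Thorner, preprint on the quasi-Riemann hypothesis for Dedekind zeta functions, October 2026.
- [EV] J. Ellenberg, A. Venkatesh, *Reflection principles and bounds for class group torsion*, IMRN (2007).
- [F] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).
- [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.
- [KS] P. Kılıçer, M. Streng, *The CM class number one problem for curves of genus 2*, arXiv, November 2015.
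- [L] B. Liu, *Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.
- [LO] J. Lagarias, A. Odlyzko, *Effective versions of the Chebotarev density theorem*, in *Algebraic Number Fields*, Academic Press, 1977.
- [LOZ] H. W. Lenstra, F. Oort, Yu. Zarhin, *Abelian subvarieties*, J. Algebra 180 (1996).
- [Mi] J. S. Milne, *Introduction to Shimura varieties*, Clay Math. Proc. 4 (2005).
- [Mo] L. Mocz, *A new Northcott property for Faltings height*, arXiv:1709.06098.
- [OAI] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\operatorname{Re}s>7/8$*, preprint, September 2026.
- [Ob] A. Obus, *On Colmez's product formula for periods of CM-abelian varieties*, Math. Ann. 356 (2013).
- [Si] A. Silverberg, *Fields of definition for homomorphisms of abelian varieties*, J. Pure Appl. Algebra 77 (1992).
- [T1] J. Tsimerman, *Brauer–Siegel for arithmetic tori and lower bounds for Galois orbits of special points*, J. Amer. Math. Soc. 25 (2012).
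- [T2] J. Tsimerman, *The André–Oort conjecture for $\mathcal A_g$*, Ann. of Math. 187 (2018).
- [YZ] X. Yuan, S.-W. Zhang, *On the averaged Colmez conjecture*, Ann. of Math. 187 (2018).
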